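\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\PR}{\mathbb P}\newcommand{\ES}{\mathbb E}
\newcommand{\Pb}{\overline{\mathbb P}}\newcommand{\Eb}{\overline{\mathbb E}}
\newcommand{\F}{\mathcal F}\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}\newcommand{\Reg}{\mathcal R}
\newcommand{\Kinf}{\mathcal K_\infty}\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}\newcommand{\bS}{\mathbf S}
\newcommand{\BK}{\mathrm{BK}}\newcommand{\ext}{\mathrm{ext}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}\par\smallskip}

\title{Quenched scaling limits for biased random walks\\ on supercritical percolation clusters}
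\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the biased random walk on the infinite cluster of supercritical bond percolation in a fixed typical environment. For every $d\ge2$ and every bias, the quenched and annealed laws of the rescaled regeneration process merge almost surely. This gives a quenched invariance principle whenever the trapping exponent $\gamma$ exceeds $2$. For $d\ge3$ and an irrational direction of the bias we also identify the quenched limit for every $\gamma\le2$. Stable fluctuations appear for $1<\gamma<2$, and the Fractional Kinetics for $\gamma<1$.
\end{abstract}

\section{Introduction}

A particle driven through a disordered medium can be delayed by the field that drives it, because the field also holds it at the bottom of dead-ends. This was predicted for percolation clusters in \cite{BD}, and trapping has since become a central theme in the theory of random walks in random environments. The notes \cite{BF} survey the subject.

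One expects such a walk to behave like a directed trap model, whose clock is a sum of heavy-tailed delays. The corresponding stable limits were obtained on $\Z$ in \cite{KKS} and on Galton--Watson trees in \cite{Ha}; on trees they can be destroyed by a lattice effect \cite{BFGH}. On $\Z^d$ they were obtained by Fribergh and Kious \cite{FK}, for heavy-tailed positive conductances.

These theorems are annealed: they average over the medium. Whether they hold in a single sample is a separate question, and on $\Z$ the answer is negative \cite{PZ}. The quenched form of \cite{FK} was proved by Fribergh, Lions and Scali \cite{FLS} for $d\ge5$, and by De Ambroggio and Scali \cite{DS} in lower dimensions. The general quenched central limit theorems of \cite{BZ,RS} concern i.i.d.\ site environments and ask for many moments of the regeneration times.

Less is known on percolation clusters. After \cite{BGP,Sz}, Fribergh and Hammond \cite{FH} located the transition of the speed and proved an annealed central limit theorem for weak bias. For stronger bias, \cite{FH} and Bowditch and Croydon \cite{BC} determined the exponents, and stable limits are conjectured up to lattice effects, see \cite[Conjecture 4.2]{BF}. Long finite clusters, which are the building blocks of traps, have recently been described in \cite{FH2,FH3,AK}. To our knowledge, no quenched limit law for the walk is available at any strength of the bias.

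This paper proves such laws. In dimensions $d\ge3$, and for all but countably many directions, they cover every strength of the bias.

\subsection{Definition of the model}

Let $d\ge2$, $p\in(p_c(d),1)$ and $q=1-p$. Let $P_p$ be bond percolation on $\Z^d$, $\Kinf$ its infinite cluster, $\mathcal I=\{0\in\Kinf\}$ and ${\bf P}=P_p[\,\cdot\mid\mathcal I]$.

Fix a strength $\lambda>0$ and a unit vector $\vec\ell$. We call $h(x)=x\cdot\vec\ell$ the \emph{height} of $x$, so that the walk is pushed upwards. By symmetry we assume $h(e_1)\ge\dots\ge h(e_d)\ge0$. An open edge $[x,y]$ has conductance $e^{\lambda(h(x)+h(y))}$ and a closed edge has conductance $0$. The quenched law $P^\omega_x$ is that of the random walk $(X_k)$ on this network started at $x$; it stays put at an isolated vertex. The annealed law is $\PR={\bf P}\times P^\omega_0$.

For $x\in\Kinf$, let $\BK(x)$ be the least $s$ such that $x$ is joined to infinity by an open path in $\{h\ge h(x)-s\}$. Set $\BK(x)=0$ for other $x$.

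\begin{theorem}[\cite{Sz,FH}]\label{t:known}
$\PR$-a.s., $h(X_n)\to\infty$ and $X_n/n$ tends to a constant $v$. There is $\zeta\in(0,\infty)$ such that
\begin{equation}\label{e:zeta}
{\bf P}[\BK(0)>s]=e^{-\zeta s+o(s)}.
\end{equation}
Put $\gamma=\zeta/(2\lambda)$. Then $h(v)>0$ if $\gamma>1$, and $v=0$ if $\gamma<1$. If $\gamma>2$, then $(X_{\lfloor nt\rfloor}-ntv)/\sqrt n$ converges under $\PR$ to a non-degenerate Brownian motion.
\end{theorem}

We say that $\vec\ell$ is \emph{irrational} if it is not a multiple of an integer vector. Equivalently, $h(\Z^d)$ is dense in $\R$.

\subsection{Main results}

Processes are indexed by $t\in[0,\infty)$. Convergence is in law for the $J_1$-topology, unless another one is named.

\begin{theorem}\label{t:main}
For ${\bf P}$-almost every $\omega$, the following holds under $P^\omega_0$.
\begin{enumerate}
\item If $d\ge2$ and $\gamma>2$, then $(X_{\lfloor nt\rfloor}-ntv)/\sqrt n$ converges to the Brownian motion of Theorem~\ref{t:known}.
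\end{enumerate}
Assume now that $d\ge3$ and that $\vec\ell$ is irrational. There are a deterministic unit vector $v_0$ with $h(v_0)>0$ and a deterministic $c_*>0$ with the following properties.
\begin{enumerate}\setcounter{enumi}{1}
\item If $\gamma=2$, then $(X_{\lfloor nt\rfloor}-ntv)/\sqrt{n\log n}\to c_*\beta_tv_0$, where $\beta$ is a real Brownian motion.
\item If $1<\gamma<2$, then $(X_{\lfloor nt\rfloor}-ntv)/n^{1/\gamma}\to-c_*\mathcal S_\gamma(t)v_0$ in the $M_1$-topology, where $\mathcal S_\gamma$ is a centred $\gamma$-stable L\'evy process without negative jumps.
\item If $\gamma=1$, then $X_{\lfloor nt\rfloor}\log n/n\to c_*tv_0$.
\item If $\gamma<1$ and $\Pi$ is the orthogonal projection on $v_0^\perp$, then
\[
\Bigl(\frac{X_{\lfloor nt\rfloor}}{n^\gamma},\frac{\Pi X_{\lfloor nt\rfloor}}{n^{\gamma/2}}\Bigr)\to\bigl(c_*\mathcal S_\gamma^{-1}(t)v_0,\ B_{\mathcal S_\gamma^{-1}(t)}\bigr).
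\]
Here $\mathcal S_\gamma$ is a $\gamma$-stable subordinator and $B$ is an independent Brownian motion on $v_0^\perp$, with deterministic covariance of rank $d-1$.
\end{enumerate}
\end{theorem}

The passage from annealed to quenched laws needs no assumption on the dimension or the direction. Call $j\ge1$ a \emph{regeneration time} if
\begin{equation}\label{e:regen}
X_j=X_{j-1}+e_1,\qquad h(X_k)<h(X_{j-1})\ \ (k<j-1),\qquad h(X_k)>h(X_j)\ \ (k>j).
\end{equation}
Let $\tau_1<\tau_2<\dots$ be these times and $\tau_0=0$. The piece $X_{[\tau_i,\tau_{i+1}]}$, translated to start at the origin, is the $i$-th \emph{block}. Put $\bar v=\ES[X_{\tau_2}-X_{\tau_1}]$. Put $\mu=\ES[\tau_2-\tau_1]$ if $\gamma>1$ and $\mu=0$ otherwise. Fix $\theta\ge0$, let $a_n=n^{1/(\gamma\wedge2)}(\log n)^\theta$ and define
\[
\bS_n(t)=\sum_{1\le i\le nt}\Bigl(\frac{X_{\tau_{i+1}}-X_{\tau_i}-\bar v}{\sqrt n},\ \frac{\tau_{i+1}-\tau_i-\mu}{a_n}\Bigr).
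\]

\begin{theorem}\label{t:transfer}
Let $d\ge2$ and let $\lambda$ and $\vec\ell$ be arbitrary. If $G$ is bounded and Lipschitz for the $J_1$-metric \eqref{e:metric}, then
\[
E^\omega_0[G(\bS_n)]-\ES[G(\bS_n)]\to0\qquad{\bf P}\text{-a.s.}
\]
In particular, if $\bS_n$ converges under $\PR$ along a sequence, then for ${\bf P}$-almost every $\omega$ it converges under $P^\omega_0$, along that sequence, to the same limit.
\end{theorem}

Parts 2--5 of Theorem~\ref{t:main} also require the following estimate, which we prove along the way.

\begin{proposition}\label{p:tail}
If $d\ge3$ and $\vec\ell$ is irrational, then $t^\gamma\,\PR[\tau_2-\tau_1>t]$ converges to some $C_\tau\in(0,\infty)$.
\end{proposition}

\begin{remark}
For $\gamma\le2$ we do not identify the limit when $d=2$ or when $\vec\ell$ is rational. Theorem~\ref{t:transfer} still applies there, and shows that every annealed subsequential limit of $\bS_n$ is a quenched one.
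\end{remark}

\begin{remark}
Proposition~\ref{p:necks} below is a mass gap for finite clusters. Such a gap was proved by Fribergh and Hammond \cite{FH3}, after the stretched exponential bounds of \cite{FH2}; see also Aoun and Khettabi \cite{AK}. We need straight segments in every window of heights, and we give a separate proof of that form.
\end{remark}

\subsection{Sketch of proof}

\subsubsection{Self-averaging}
Following \cite{BS,BZ}, we bound the variance of $E^\omega_0[G(\bS_n)]$ by revealing the environment slab after slab. A slab contributes only if two independent walks in the same environment enter it close to each other. This happens for at most $n^{3/5+o(1)}$ slabs (Section~\ref{s:two}). One trap can change $G(\bS_n)$ by a quantity of order one. However, the trap lies ahead of the two walks and is independent of their meeting. The mean square of its effect is $n^{-1+o(1)}$ for every $\gamma$ (Section~\ref{s:var}).

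\subsubsection{The time spent in one deep trap}
Here we use the main idea of \cite{FK}. A long block contains a single deep trap. One collapses the trap to a point and sums over its position in the block. The duration then factorises into the strength of the trap and an independent quantity describing the walk around it.

In \cite{FK} the trap is one edge, whose tail is prescribed. Ours has logarithmic length, and its closed boundary is part of the environment in which the walk escapes. We therefore collapse only the part beyond a cut-edge lying well inside the trap. The walk enters this part many times, so a law of large numbers replaces the exponential variables of \cite{FK}. Once it has climbed past the cut-edge on the outside, it does not come back (Sections~\ref{s:perco} and~\ref{s:trap}).

\subsubsection{Conclusion}
The factorisation has a polynomially small error. Thus the tail of a block inherits an approximate renewal equation from the trap, and we solve it as in Goldie's implicit renewal theory \cite{Go} (Section~\ref{s:renewal}). Classical results on i.i.d.\ sums and Theorem~\ref{t:transfer} then finish the proof.

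\section{Notations}

We use the Euclidean norm, and $B(x,r)$ is the closed ball in $\Z^d$. The coordinates $x_2,\dots,x_d$ are called \emph{lateral}. Let $S[a,b)=\{x:a\le h(x)<b\}$. A \emph{cluster in a set} is a connected component for the open edges with both endpoints in that set. An edge \emph{touches} a set if it has an endpoint in it. We write
\[
y^-=y-e_1,\qquad U_y=\{y^-\}\cup\{x:h(x)<h(y^-)\}.
\]
An edge changes the height by at most $h(e_1)\in[d^{-1/2},1]$. Hence
\begin{equation}\label{e:cut}
[y^-,y]\text{ is the only edge touching both }U_y\text{ and }\{y\}\cup\{h>h(y)\}.
\end{equation}

Let $\F_s$ be generated by the edges touching $\{h<s\}$, and let $\sigma_s=\inf\{k:h(X_k)\ge s\}$. The quenched law of $X_{[0,\sigma_s]}$ is $\F_s$-measurable. We write $\PR_0=P_p\times P^\omega_0$ for the unconditioned annealed law, and $E_p$ for expectation under $P_p$. For a finite path $\pi$, $P^\omega(\pi)$ is the product of its transition probabilities. An open edge has transition probability at least $e^{-2\lambda}/(2d)$.

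Let $\BK_r(z)$ be the least $s$ such that an open path in $\{h\ge h(z)-s\}$ joins $z$ to $B(z,r)^c$, or $0$ if there is no such $s$. It depends only on the edges touching $B(z,r)$, and $\BK_r\le\BK$ on $\Kinf$.

For a c\`adl\`ag function $f$ put $\tilde f(t)=e^{-t}f(t)/(1+|f(t)|)$, and let
\begin{equation}\label{e:metric}
{\bf d}(f,g)=\inf_\upsilon\Bigl\{\sup_t|\upsilon(t)-t|+\sup_t|\tilde f(\upsilon(t))-\tilde g(t)|\Bigr\},
\end{equation}
where $\upsilon$ ranges over increasing homeomorphisms of $[0,\infty)$. This metric induces the $J_1$-topology, by \cite[Theorem 16.1]{Bi}.

Constants $c,C$ depend on $d,p,\lambda,\vec\ell$ and may vary. A quantity is \emph{negligible} in $n$ if it is $O(n^{-k})$ for all $k$.

\section{Some previous results: exit from large boxes}

Complete $\vec\ell$ to an orthonormal basis $(\vec\ell,f_2,\dots,f_d)$.

\begin{theorem}[Theorem 1.10 of \cite{FH}]\label{t:box}
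Let $\alpha>d+3$. The $\PR$-probability that the walk leaves the box $\{|h(z)|<L,\ |z\cdot f_i|<L^\alpha\text{ for }i\ge2\}$ at a point of height less than $L$ is at most $Ce^{-cL}$.
\end{theorem}

We also use the classical bound \cite[Section 8.4]{Gr}
\begin{equation}\label{e:finite}
P_p[\text{the cluster of $0$ is finite with diameter at least }s]\le Ce^{-cs}.
\end{equation}
It shows that Theorem~\ref{t:box} holds under $\PR_0$ as well.

\begin{lemma}\label{l:back}
We have $\PR_0[\inf_kh(X_k)\le-L]\le Ce^{-cL}$.
\end{lemma}
\begin{proof}
Let the walk leave successively the boxes of sizes $L,2L,4L,\dots$, each centred at the previous exit point. The $k$-th centre has at most $(2^kL)^C$ possible positions. By Theorem~\ref{t:box} and a union bound, all exits are through the top except with probability $Ce^{-cL}$. In that case the walk stays above $-L$.
\end{proof}

\section{Regeneration times}

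The times \eqref{e:regen} are a variant of those of \cite{SZ,Sz}. As in \cite{FK}, they are designed to make the blocks independent. They depend on the trajectory alone, which will be important. Almost surely there are none on $\mathcal I^c$. Let
\[
\mathsf N=\{[-e_1,0]\text{ is open, and }h(X_k)>0\text{ for all }k\ge1\}.
\]
Almost surely $\mathsf N\subset\mathcal I$, since the walk is recurrent on a finite cluster.

\begin{proposition}\label{p:regen}
\begin{enumerate}
\item[(i)] $\PR_0[\mathsf N]>0$. We write $\Pb=\PR_0[\,\cdot\mid\mathsf N]$.
\item[(ii)] Under $\PR$ all $\tau_i$ are finite. For $i\ge1$, the path $X_{\tau_i+\cdot}-X_{\tau_i}$ has law $\Pb$, and is independent of $X_{[0,\tau_i]}$ and of the edges touching $U_{X_{\tau_i}}$. In particular the blocks of index $i\ge1$ are i.i.d.
\item[(iii)] Under $\PR$ and under $\Pb$, the diameter of $X_{[0,\tau_1]}$ exceeds $s$ with probability at most $Ce^{-s^c}$.
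\item[(iv)] If $\varphi\ne0$ is a linear form with $\varphi(\bar v)=0$, then $\Eb[\varphi(X_{\tau_1})^2]>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Under $\PR$ the height attains its minimum for a last time. By the Markov property and translation invariance, $\PR_0[h(X_k)>0\ \forall k\ge1]>0$. Opening $[-e_1,0]$ affects the quenched probability of this event only through the first step, hence by a bounded factor. This proves (i).

Let $\pi$ be a path of length $j$, ending at $y$, that satisfies the first two conditions of \eqref{e:regen}. Given that the walk follows $\pi$ and then stays above $h(y)$, the earlier regeneration times are determined by $\pi$. The weight $P^\omega(\pi)$ depends on the edges touching $U_y$ and vanishes unless $[y^-,y]$ is open. The quenched law of a continuation staying above $h(y)$ depends on the edges touching $\{y\}\cup\{h>h(y)\}$. By \eqref{e:cut} the annealed weights factorise. This gives (ii) by induction, once $\tau_1$ is known to be finite.

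For (iii), let $E_j$ be the event that at time $\sigma_{jL}$ the walk steps by $e_1$, and then stays strictly above its new position until $\sigma_{(j+1)L}<\infty$. By (i), on $\{\sigma_{jL}<\infty\}$ this event has probability at least $c$ given $\F_{jL}$ and $X_{[0,\sigma_{jL}]}$. So one of $E_1,\dots,E_L$ occurs, except with $\PR$-probability $Ce^{-cL}$. Up to the same error, Theorem~\ref{t:box} keeps the walk in $B(0,L^C)$ until $\sigma_{L^2+L}$. By Lemma~\ref{l:back} and a union bound over this ball, it also does not descend by $L-3$ after any of the times $\sigma_{jL}$, $j\le L+1$. Then $\tau_1\le\sigma_{L^2+L}$. This proves (iii) for $\PR$, and $\Pb\le C\PR$.

Finally, with positive $\Pb$-probability the walk regenerates after the single step $e_1$. The same is true after the four steps $e_1,e_i,e_1,e_1$. If $\varphi(X_{\tau_1})=0$ almost surely, then $\varphi(e_1)=\varphi(3e_1+e_i)=0$ for all $i$, so $\varphi=0$.
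\end{proof}

Set $K=K_n=\lceil(\log n)^A\rceil$, with $A\ge2$ so large that the bound in (iii) is negligible at $s=K$. Let $\Reg_n$ be the event that either the cluster of $0$ has diameter less than $K$, or $\mathcal I$ holds and
\begin{itemize}
\item the blocks of index $0\le i\le n^2$ have diameter at most $K$;
\item each vertex $z$ visited in these blocks is visited at most $K^{d+2}e^{2\lambda\BK_K(z)}$ times.
\end{itemize}

\begin{lemma}\label{l:regular}
$\PR_0[\Reg_n^c]$ is negligible. Moreover $\Pb[\tau_1>t]\le t^{-\gamma+o(1)}$.
\end{lemma}
\begin{proof}
The diameters are handled by \eqref{e:finite} and Proposition~\ref{p:regen}. The time intervals $[\tau_i,\tau_{i+1})$ occupy disjoint ranges of heights. So all visits to $z$ occur before the first exit from $B(z,K)$ that follows the first of them. Apply Lemma~\ref{l:elec}(a) and a union bound over $z\in B(0,n^3)$. On $\Reg_t\cap\mathcal I$ we have $\tau_1\le K^C\max_{|z|\le K}e^{2\lambda\BK(z)}$, and \eqref{e:zeta} gives the last claim.
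\end{proof}

\section{Two walks in the same environment seldom meet}\label{s:two}

Let $X$ and $X'$ start at $0$ and be independent given $\omega$, which has law $P_p$. An integer level $s$ is \emph{$R$-close} if $\sigma_s$ and $\sigma'_s$ are finite and $|X_{\sigma_s}-X'_{\sigma'_s}|\le R$.

\begin{proposition}\label{p:close}
For $n,R\ge1$, the expected number of $R$-close levels in $[0,n]$ is at most $CR^{11}n^{3/5}$.
\end{proposition}

Estimates of this kind go back to \cite{BZ,RS}. We only need a lower bound on an escape probability, and this reduces to a statement about independent environments. Fix a linear form $\varphi$ of norm one with $\varphi(\bar v)=0$. It is independent of $h$, because $h(\bar v)>0$.

\subsection{Walks in independent environments}

\begin{lemma}\label{l:apart}
There are $r,c>0$ with the following property. Let $|h(y)-h(y')|\le1$ and $\varphi(y)-\varphi(y')\ge r$, and run from $y$ and $y'$ two independent paths of law $\Pb$. With probability at least $cn^{-3/5}$, all vertices $u$ of the first and $u'$ of the second with $|h(u)-h(u')|\le1$ and $h(u)\le h(y)+n$ satisfy
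\[
|u-u'|\ge2\max\bigl\{1,(h(u)-h(y)-1)_+^{1/11}\bigr\}.
\]
\end{lemma}
\begin{proof}
Reveal the blocks one at a time, always extending the path whose current endpoint is lower. Let $Y_k,Y'_k$ be the endpoints after $k$ steps, and put
\[
Z_k=r+\varphi(Y_k-y)-\varphi(Y'_k-y')\le\varphi(Y_k)-\varphi(Y'_k).
\]
This is a martingale. Its increments are conditionally distributed as $\pm\varphi(X_{\tau_1})$ under $\Pb$, with variance $\varsigma^2>0$. Let $\vartheta(k)=\max(\sqrt r,k^{1/10})$ and $c_d=\sqrt d+5$. Let $T$ be the first $k\ge1$ such that the $k$-th revealed block has diameter larger than $\vartheta(k)$, or $Z_k<c_d\vartheta(k+1)$. We take $r$ large; in Steps 1 and 2 the constants do not depend on $r$.

\step{Step 1: an upper bound on $T$}
If $Z_T<0$, the last block has diameter larger than $\vartheta(T)$. So $E[(Z_T)_-;T<\infty]\le1$ by Proposition~\ref{p:regen}(iii). For $x\ge r$ let $T_x$ be the first time that $Z\ge x$. Optional stopping gives $P[T_x\le T\wedge k]\le(r+1)/x$. Applied to $Z_j^2-\varsigma^2j$, it gives
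\[
\varsigma^2E[T\wedge T_x\wedge k]\le2x^2+2E\max_{j\le k}(Z_j-Z_{j-1})^2\le2x^2+Ck^{1/3}.
\]
Taking $x=k^{1/3}$ we get $P[T>k]\le Crk^{-1/3}$, which is trivial if $k^{1/3}<r$. Hence $E[\vartheta(T+1)]\le C\sqrt r$.

\step{Step 2: a lower bound on $T$}
Separating the two reasons for stopping,
\[
E[Z_T;T\le k]\le c_dE[\vartheta(T+1)]+\sum_{j\ge1}(r+\varsigma\sqrt j)\,\Pb\bigl[\diam X_{[0,\tau_1]}>\vartheta(j)\bigr]^{1/2}\le r/2.
\]
Since $E[Z_{T\wedge k}]=r$, H\"older's inequality yields $r/2\le\|Z_k\|_6P[T>k]^{5/6}$. By Burkholder's inequality $\|Z_k\|_6\le r+C\sqrt k$. Fixing $r$, we obtain $P[T>k]\ge ck^{-3/5}$.

\step{Step 3: conclusion}
After $Cn$ steps both endpoints are above $h(y)+n+1$. Suppose $T>Cn$, and let $k$ be the step at which the later of the blocks of $u$ and $u'$ is revealed. Say it is the block of $u$; the other case is symmetric. It starts at $Y_{k-1}$. Every block of the second path revealed so far starts at height at most $h(Y_{k-1})$, while $h(u')\ge h(Y_{k-1})-1$. Each block rises by at least $d^{-1/2}$, so $u'$ is in one of the last $\sqrt d+2$ of them. Therefore
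\[
\varphi(u)-\varphi(u')\ge Z_{k-1}-(\sqrt d+3)\vartheta(k)\ge2\vartheta(k).
\]
It remains to note that $h(u)-h(y)-1\le k\vartheta(k)\le\vartheta(k)^{11}$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:close}}

Let $\mathcal G_s$ be generated by $\F_s$ and the two walks stopped at level $s$. We claim that, on $\{\sigma_s,\sigma'_s<\infty\}$,
\begin{equation}\label{e:escape}
P\bigl[\text{no level in }[s+CR^{11},s+n]\text{ is $R$-close}\mid\mathcal G_s\bigr]\ge cn^{-3/5}.
\end{equation}
The proposition follows. Indeed, make an attempt at the first close level, and each further attempt at the first close level at least $CR^{11}$ higher than the previous one. The number of attempts in $[0,n]$ has mean at most $Cn^{3/5}$, and each accounts for at most $CR^{11}$ close levels.

To prove \eqref{e:escape} we may assume that $n$ is large. Let $x,x'$ be the two current positions, labelled so that $\varphi(x)\ge\varphi(x')$. Fix a lattice vector $u_0$ with $|h(u_0)|\le1$ and $\varphi(u_0)$ large, and then a large integer $L$. Let $\pi$ start at $x$, make $L$ steps $e_1$, follow a shortest path with displacement $u_0$, and make $L$ more steps $e_1$. Call its endpoint $y$. Let $\pi'$ go from $x'$ by steps $e_1$ to the point $y'$ with $h(y)-h(e_1)<h(y')\le h(y)$. Then $\varphi(y)-\varphi(y')\ge r$. Both paths have bounded length and lie in $\{h\ge s\}$, and all their vertices other than $y,y'$ are lower than $y'$.

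Let $\mathsf S$ be the set of pairs $(\beta,\beta')$ of paths from $y$ and $y'$, stopped at level $s+n$, that stay strictly above their starting points and satisfy the conclusion of Lemma~\ref{l:apart}. For such a pair no edge touches both paths. The edges touching them are independent of $\mathcal G_s$, and the only edges of $\pi,\pi'$ among them are $[y^-,y]$ and $[y'^-,y']$. Requiring $\pi$ and $\pi'$ to be open, we see that the walks follow $\pi\beta$ and $\pi'\beta'$ with conditional probability at least
\[
c\,E_p\bigl[\1_{\{[y^-,y]\text{ open}\}}P^\omega(\beta)\bigr]\,E_p\bigl[\1_{\{[y'^-,y']\text{ open}\}}P^\omega(\beta')\bigr]\ge c\,\Pb[\beta]\,\Pb[\beta'].
\]
Here $\Pb[\beta]$ is the $\Pb$-probability that the walk begins with the translate of $\beta$. These events are disjoint. Summing over $\mathsf S$ and using Lemma~\ref{l:apart} gives \eqref{e:escape}.\qed

\section{The quenched law concentrates around the annealed law}\label{s:var}

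\begin{proposition}\label{p:var}
Let $G$ be bounded by $1$ and $1$-Lipschitz for ${\bf d}$. The ${\bf P}$-variance of $E^\omega_0[G(\bS_n)]$ is at most $n^{-2/5+o(1)}$.
\end{proposition}
\begin{proof}
Put $G_n=G-\ES[G(\bS_n)]$ and $F=\1_{\mathcal I}G_n(\bS_n)$. We must bound $E_p[(E^\omega_0F)^2]$.

\step{Step 1: the effect of a few blocks}
For a finite list $L$ of blocks, let $\bar G(L)$ be the mean of $G_n(\bS_n)$ when the first blocks are those of $L$ and the others are i.i.d.\ with their usual law. Thus $\bar G(\emptyset)=0$. Let $L'$ be $L$ followed by $k$ blocks of diameter at most $K$ and total duration $T$. Use the same continuation for both lists, and a time change that absorbs the $k$ extra steps. By \eqref{e:metric},
\begin{equation}\label{e:influence}
|\bar G(L')-\bar G(L)|\le C\min\bigl\{1,\ kK/\sqrt n+T/a_n\bigr\}.
\end{equation}
Also, blocks of index larger than $n(\log n)^2$ have a negligible effect on $G$.

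Let $L(s)$ list the blocks between $\tau_1$ and the first regeneration point of height larger than $s+1$, with $L(s)=\emptyset$ on $\mathcal I^c$. By Proposition~\ref{p:regen}(ii),
\begin{equation}\label{e:cond}
\ES_0[F\mid\F_s]=\ES_0[\bar G(L(s))\mid\F_s].
\end{equation}
Let $\hat L(s)$ be the list obtained by applying the same definition to the finite path $X_{[0,\sigma_{s+3K}]}$. It is empty if this time is infinite or if no such point exists. On $\Reg_n$ the walk never descends by more than $K$ during the blocks concerned. So $\hat L(s)=L(s)$ on $\Reg_n$ for $0\le s\le n^{3/2}$.

\step{Step 2: the martingale}
Let $s_j=10jK$ and $M_j=\ES_0[F\mid\F_{s_j}]$, for $1\le j\le J=\lceil n(\log n)^2\rceil+1$. On $\Reg_n\cap\mathcal I$ the list $L(s_J-3K)$ has at least $n(\log n)^2$ blocks. The variable $E^\omega_0[\bar G(\hat L(s_J-3K))]$ is $\F_{s_J}$-measurable. Hence $E^\omega_0F-M_J$ is negligible in $L^2$.

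By \eqref{e:zeta}, \eqref{e:finite}, Lemma~\ref{l:regular} and the choice of $a_n$,
\begin{equation}\label{e:square}
\Eb\bigl[\min(1,\tau_1/a_n)^2\bigr]+E_p\bigl[\min(1,e^{2\lambda\BK_K(0)}/a_n)^2\bigr]\le n^{-1+o(1)}.
\end{equation}
The list $L(s_1)$ has at most $CK$ blocks. So \eqref{e:influence}, \eqref{e:cond} and \eqref{e:square} give $E_p[M_1^2]\le n^{-1+o(1)}$.

\step{Step 3: localising one increment}
Fix $j<J$ and put
\[
\chi=\bar G(\hat L(s_{j+1}))-\bar G(\hat L(s_j-3K)).
\]
The quenched mean of the second term is $\F_{s_j}$-measurable. By \eqref{e:cond}, $M_{j+1}-M_j$ therefore equals $\ES_0[\chi\mid\F_{s_{j+1}}]-\ES_0[\chi\mid\F_{s_j}]$, up to an error negligible in $L^2$.

Let $b=s_j-6K$. For a vertex $x$ define
\[
\Xi_x=C\min\Bigl\{1,\ K^{4d+3}\Bigl(n^{-1/2}+a_n^{-1}\max_{z\in B(x,K^3),\,h(z)>s_j-3K}e^{2\lambda\BK_K(z)}\Bigr)\Bigr\}.
\]
This variable is independent of $\F_b$, and $E_p[\Xi_x^2]\le n^{-1+o(1)}$ by \eqref{e:square}.

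Take $x=X_{\sigma_b}$. On $\Reg_n\cap\mathcal I$ the walk stays in $B(x,K^3)$ from $\sigma_b$ to $\sigma_{s_{j+1}+3K}$. The two lists in $\chi$ then differ by at most $CK$ blocks, all above $s_j-3K$. By \eqref{e:influence} and the bound on visits in $\Reg_n$, we have $|\chi|\le\Xi_x$. Let $\tilde\chi$ equal $\chi$ when this confinement and this inequality hold, and $0$ otherwise. Then $\tilde\chi=\chi$ on $\Reg_n$, and
\[
E^\omega_0[\tilde\chi]=\sum_\pi P^\omega(\pi)\,Y_\pi(\omega).
\]
The sum is over the possible values $\pi$ of $X_{[0,\sigma_b]}$, and $Y_\pi$ is the quenched mean of $\tilde\chi$ for a walk continuing $\pi$. If $\pi$ ends at $x$, then $Y_\pi$ depends only on the edges in $B(x,2K^3)$, and $|Y_\pi|\le\Xi_x$.

\step{Step 4: conclusion}
Let $\xi_\pi=E_p[Y_\pi\mid\F_{s_{j+1}}]-E_p[Y_\pi\mid\F_{s_j}]$. The weights $P^\omega(\pi)$ are $\F_b$-measurable, so $M_{j+1}-M_j$ equals $\sum_\pi P^\omega(\pi)\xi_\pi$ up to a negligible error.

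If the endpoints of $\pi$ and $\pi'$ are more than $5K^3$ apart, then $\xi_\pi$ and $\xi_{\pi'}$ are independent and centred given $\F_{s_j}$. In every case,
\[
E_p\bigl[|\xi_\pi\xi_{\pi'}|\bigm|\F_b\bigr]\le\sup_xE_p[\Xi_x^2]\le n^{-1+o(1)}.
\]
Thus $E_p[(M_{j+1}-M_j)^2]$ is at most $n^{-1+o(1)}P[b\text{ is $5K^3$-close}]$ plus a negligible term. We sum over $j$ and apply Proposition~\ref{p:close}, with $s_J=n^{1+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:transfer}]
Along $n_k=k^4$, use Proposition~\ref{p:var} and the Borel--Cantelli lemma. For $n_k\le n\le n_{k+1}$, the path $\bS_n$ is obtained from $\bS_{n_k}$ by rescaling time and the coordinates by factors $1+O(1/k)$. Use the corresponding time change up to time $\log n$, and a shift afterwards. This gives the deterministic bound ${\bf d}(\bS_n,\bS_{n_k})\le C(\log n)/k$, which tends to $0$. The last assertion follows because, on a separable metric space, countably many bounded Lipschitz functions determine weak convergence.
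\end{proof}

\section{Long finite clusters have many necks}\label{s:perco}

In Sections~\ref{s:perco} to~\ref{s:renewal} we assume $d\ge3$. An \emph{animal} is a finite connected subgraph $D$ of $\Z^d$. Its \emph{extent} is $\ext(D)=\max_Dh-\min_Dh$, and $|D|$ is its number of vertices. Its \emph{weight} $w(D)$ is the $P_p$-probability that $D$ is an open cluster. Let $\A_n$ be the set of animals of extent at least $n$ having $0$ as a lowest vertex. The weight of a set of animals is the sum of their weights.

If $D$ lies in a slab or half-space, and has at most $s$ vertices within height $1$ of its faces, then
\begin{equation}\label{e:seal}
P_p[D\text{ is a cluster in that region}]\le q^{-2ds}w(D).
\end{equation}

\subsection{Good and bad cells}

For an integer $R$ and $i\in\Z^d$ define the \emph{cell}
\[
Q_i=\{x:\lfloor h(x)/R\rfloor=i_1,\ \lfloor x_k/R\rfloor=i_k\text{ for }k\ge2\}.
\]
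Cells with the same $i_1$ form a \emph{layer}. Distances between cells are sup-distances between indices, and cells at distance $1$ are \emph{$*$-adjacent}. An edge joins equal or $*$-adjacent cells. Let $Q_i^+$ be the union of the cells within distance $\kappa$ of $Q_i$. The constant $\kappa=\kappa(d)$ is chosen so that $Q_i^+$ contains a cube containing the $(2R+1)$-neighbourhood of the cells at distance at most $1$ from $Q_i$.

Call $Q_i$ \emph{good} if the following two properties hold, all connections being inside $Q_i^+$.
\begin{itemize}
\item Some vertex of $Q_i$ is connected to distance $2R$.
\item Every vertex of a cell at distance at most $1$ from $Q_i$ that is connected to distance $R$ is connected to $Q_i$.
\end{itemize}
We use a standard renormalisation estimate, see \cite{Pi,AP} and \cite[Section 7.4]{Gr}. For fixed $c'>0$, except with probability $Ce^{-cn}$, a cube of side $n$ contains a cluster that meets every subcube of side $c'n$ and contains every open path of the cube of diameter at least $c'n$. Hence there are $c_0>0$ and $R_0$ such that
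\begin{equation}\label{e:bad}
P_p[Q_i\text{ is bad}]\le e^{-c_0R}\qquad(R\ge R_0).
\end{equation}

\begin{lemma}\label{l:slab}
There are an integer $L_0\ge4$ and $c>0$ with the following property. Let $S=S[a,a+L_0)$, let $Y$ be a subset of a line parallel to $e_1$, and let $z\in S\setminus Y$. Then $z$ is joined to infinity in $S\setminus Y$ with probability at least $c$.
\end{lemma}
\begin{proof}
Take $R$ large and $L_0=(2\kappa+2)R$, so that $S$ contains the sets $Q_i^+$ of a whole layer. This layer is a copy of $\Z^{d-1}$, with $d-1\ge2$. By \eqref{e:bad} and a Peierls argument, each of its cells starts an infinite path of good cells with probability at least $1/2$. Such a path carries an infinite cluster in $S$. By Harris' inequality we may also require a bounded set of edges to be open. We use this to join $z$ to the nearest cell of the layer, and to open all edges of $S$ within lateral sup-distance $1$ of the line. The latter edges allow any path to go around $Y$.
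\end{proof}

The next lemma is a contour argument in the manner of \cite{KZ}. Let $I$ be an interval of layers. Let $H$ be a slab, a half-space or $\Z^d$, containing $Q_i^+$ for all cells of $I$. Suppose that $x$ lies in a cell of $I$, and that its cluster in $H$ is finite with diameter at least $2R$. Among the cells of $I$ meeting this cluster, let $\mathcal C$ be the $*$-connected component of the cell of $x$. Let $\Gamma$ be the set of cells of $I\setminus\mathcal C$ that are $*$-adjacent to $\mathcal C$ and are joined to infinity by a nearest-neighbour path in $I\setminus\mathcal C$.

\begin{lemma}\label{l:contour}
\begin{enumerate}
\item[(a)] Every lateral half-line of cells starting in $\mathcal C$ meets $\Gamma$. In each layer, the projection of $\mathcal C$ on a lateral axis is contained in that of $\Gamma$.
\item[(b)] $\Gamma$ is connected and its cells are bad. The diameter of $\mathcal C$ is at most $|\Gamma|$.
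\item[(c)] There is $c_1>0$ such that, for all large $R$, the above situation occurs with $|\Gamma|\ge s$ with probability at most $e^{-c_1Rs}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The cell following the last cell of $\mathcal C$ on the half-line is in $\Gamma$. For the projection on one lateral axis, use a half-line along another one; this requires $d\ge3$.

Tim\'ar \cite{Ti} proved that the outer $*$-boundary of a finite $*$-connected set, as seen from infinity, is connected. His theorem applies to the lattice $I\times\Z^{d-1}$, because its cycles are generated by unit squares. So $\Gamma$ is connected. A cell of $\Gamma$ misses the cluster while a $*$-adjacent cell meets it, so it is bad. The bound on the diameter follows from (a).

By (a) and (b), a set $\Gamma$ of size $s$ has at most $C^s$ possible values. It contains $s/(2\kappa+1)^d$ cells with disjoint sets $Q_i^+$. Now (c) follows from \eqref{e:bad}.
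\end{proof}

We enlarge $R_0$ so that (c) holds for $R\ge R_0$, and set $r_0=(\kappa+1)R_0$.

\subsection{The cost of a finite crossing}

\begin{lemma}\label{l:narrow}
There is $C_0$ such that the following holds for large $n$, with $n'=C_0n^{1-1/d}$. Let $a\in\R$, $b\in\{a+n,\infty\}$ and $x\in S[a+r_0,b-r_0)$. Outside an event of probability $e^{-3\zeta n}$, if the cluster of $x$ in $S[a,b)$ is finite, then:
\begin{itemize}
\item the cluster $C'$ of $x$ in $S[a+r_0,b-r_0)$ has diameter at most $C_0n$;
\item there are integers $a'\in[a+r_0,a+n']$ and $b'\in[b-n',b-r_0]$, with $b'=\infty$ if $b=\infty$, such that at most $n'$ vertices of $C'$ have height in $[a',a'+1)\cup[b'-1,b')$.
\end{itemize}
\end{lemma}
\begin{proof}
Clusters of diameter less than $2R_0$ need no argument. Otherwise apply Lemma~\ref{l:contour} with $R=R_0$, $H=S[a,b)$ and $I$ maximal. The cells meeting $C'$ belong to $\mathcal C$, and $|\Gamma|\le Cn$ outside the exceptional event. Among the first $n^{1-1/d}$ layers above $a+r_0$, one contains at most $Cn^{1/d}$ cells of $\Gamma$. By (a) it contains at most $Cn^{1-1/d}$ cells of $\mathcal C$. Let $a'$ be its bottom, and choose $b'$ symmetrically.
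\end{proof}

Let $\mathsf C(x,a,n)$ be the event that the cluster of $x$ in $S[a,a+n)$ is finite, and that $x$ lies on an open path in $S[a+r_0,a+n-r_0)$ coming within height $1$ of both faces of this smaller slab.

\begin{lemma}\label{l:cost}
We have $w(\A_n)=e^{-\zeta n+o(n)}$ and $\sup_{x,a}P_p[\mathsf C(x,a,n)]\le e^{-\zeta n+o(n)}$.
\end{lemma}
\begin{proof}
By \eqref{e:finite}, animals in $\A_n$ of diameter larger than $Cn$ have weight at most $e^{-3\zeta n}$. For any other $D\in\A_n$, consider the event that $D$ is the cluster of $0$ once $[-e_1,0]$ is removed, that this edge is open, and that $-e_1$ is joined to infinity in $\{h\le h(-e_1)\}$. These events are disjoint, and by Lemma~\ref{l:slab} each has probability at least $cw(D)$. On each of them some $z\in B(0,Cn)$ has $\BK(z)>n$. So \eqref{e:zeta} gives the upper bound on $w(\A_n)$.

Conversely, if $\BK(0)>n$, the cluster of $0$ in $\{h\ge-n\}$ is finite. Apply Lemma~\ref{l:narrow}, and let $D$ be the cluster of $0$ in $\{h\ge a'\}$. It comes within height $1$ of $a'$, because $0\in\Kinf$. By \eqref{e:seal}, and summing over $a'$ and over a lowest vertex of $D$,
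\[
P_p[\BK(0)>n]\le e^{-3\zeta n}+e^{o(n)}w(\A_{n-n'-1}).
\]
This gives the lower bound.

On $\mathsf C(x,a,n)$, Lemma~\ref{l:narrow} yields in the same way a cluster in $S[a',b')$ that is contained in $C'$ and has extent at least $n-2n'-2$. We conclude by \eqref{e:seal} and the upper bound on $w(\A_n)$.
\end{proof}

\subsection{Most slabs are thin}

Let $L=(2\kappa+1)R$ and $S_j=S[jL,(j+1)L)$. Each $S_j$ consists of $2\kappa+1$ layers. We say that $S_j$ is \emph{$\rho$-thin} for $D$ if each lateral coordinate varies by at most $\rho$ over the vertices of $D$ in the middle layer of $S_j$. The following coarse-graining is in the spirit of \cite{CI}.

\begin{lemma}\label{l:thin}
For every $\eps>0$ there are $R\in3L_0\mathbb N$, $\rho$ and $c>0$ such that the following holds for large $n$, with $N=\lfloor n/L\rfloor$. The animals of $\A_n$ for which more than $\eps N$ of $S_0,\dots,S_{N-1}$ are not $\rho$-thin have weight at most $e^{-(\zeta+c)n}$.
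\end{lemma}
\begin{proof}
Suppose that the cluster of $0$ is such an animal. Apply Lemma~\ref{l:contour} with $H=\Z^d$. By (c) we may assume $|\Gamma|\le C_1N$, at a cost $e^{-2\zeta n}$, with $C_1$ \emph{independent of $R$}. Let $g_j$ be the number of cells of $\Gamma$ in $S_j$. Put $C_2=2C_1/\eps$ and $\rho=2R(C_2+\kappa+3)$. The set $\mathcal J$ of indices $j$ such that $g_j\le C_2$ and $S_j$ is not thin has at least $\eps N/2$ elements.

For each $j<N$ choose a vertex $x_j$ of the animal such that $\mathsf C(x_j,jL,L)$ holds. Let $j\in\mathcal J$. By (a), the cluster of $x_j$ in $S_j$ stays within lateral distance $C_2$ of the cell of $x_j$, counted in cells. Since $S_j$ is not thin, (a) also provides a cell of $\Gamma$ in the middle layer at lateral distance at least $C_2+\kappa+2$ from that cell. Its badness depends on edges of $S_j$, and is independent of the confined crossing event at $x_j$.

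Different slabs are independent. So, once all these objects are specified, Lemma~\ref{l:cost} and \eqref{e:bad} bound the probability by
\[
\exp\bigl(N(-\zeta L+o(R))-c_0R\eps N/2\bigr).
\]
There are at most $C^N$ choices for $\Gamma$, $\mathcal J$ and the bad cells, with $C$ independent of $R$. Given $\Gamma$, (a) leaves at most $CR^dg_j^{d-1}$ choices for $x_j$, and $\prod_jg_j\le C_1^N$. The total number of choices is therefore $e^{N\cdot O(\log R)}$. It suffices to take $R$ large.
\end{proof}

\subsection{Creating necks}

For $D\in\A_n$, a \emph{neck} is a slab $S[iL_0,(i+1)L_0)$ in which the vertices of $D$, if any, lie on one line parallel to $e_1$. For a general animal we first translate a lowest vertex to $0$. A \emph{cut-edge} of $D$ is an edge $[y^-,y]$ of $D$ such that no other vertex of $D$ has height in $[h(y^-),h(y)]$. A neck with vertices of $D$ on both sides contains a cut-edge.

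\begin{proposition}\label{p:necks}
For every $\eps\in(0,1)$ there is $\beta>0$ such that the following holds for large $n$. The animals $D\in\A_n$ for which some interval of heights of length $\eps\,\ext(D)$ contains fewer than $\beta\,\ext(D)$ necks have weight at most $e^{-(\zeta+\beta)n}$.
\end{proposition}
\begin{proof}
We use a counting argument of the type of Kesten's pattern theorem \cite{Ke}. By summation we may assume $\ext(D)\in[n,n+1)$. Slabs outside the range of $D$ are necks. So it is enough to treat one interval $\mathcal V\subset[0,n]$ with integer endpoints and length $\lfloor\eps n/3\rfloor$. By Lemma~\ref{l:thin} with $\eps/6$, we may assume that $\mathcal V$ contains at least $c_2n$ thin slabs. Let $k=\lceil\beta'n\rceil$, and let $\mathcal E$ be the set of remaining animals with fewer than $k$ necks in $\mathcal V$.

In a thin slab we modify $D$ as follows. Take the first three slabs of thickness $L_0$ in the middle layer. Take a vertex $u$ of $D$ in this layer, and the column of points whose lateral coordinates are within $\rho$ of those of $u$. In the first and third slabs, add all vertices and edges of the column. In the second, delete $D$, and join the two added pieces by the segment of $u+\Z e_1$. The result is connected, belongs to $\A_n$ and has a neck in the second slab. The weight changes by a bounded factor. Given the result and the position of this neck, there are boundedly many possibilities for $D$.

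Perform the modification in any $k$ thin slabs of $\mathcal V$. The image has at most $4k$ necks in $\mathcal V$, so it arises in at most $2^{4k}C^k$ ways. Hence
\[
\binom{\lfloor c_2n\rfloor}{k}c^kw(\mathcal E)\le(16C)^kw(\A_n).
\]
Thus $w(\mathcal E)\le(Ck/n)^kw(\A_n)$, which is at most $e^{-k}w(\A_n)$ if $\beta'$ is small. Lemma~\ref{l:cost} completes the proof.
\end{proof}

\section{A long block is spent in a single dead-end}\label{s:trap}

\subsection{Dead-ends and their strength}

Let $\D$ be the set of animals whose only lowest vertex is $0$, and $\D_0$ the subset of those without cut-edge. We call $y$ an \emph{entrance} if $[y^-,y]$ is open and the cluster $D_y$ of $y$, after removal of this edge, belongs to $y+\D$. Then $D_y$ is a \emph{dead-end}.

For $D\in\D$ define its \emph{strength}
\[
V(D)=2+2e^{\lambda h(e_1)}\sum_{[x,x']\in E(D)}e^{\lambda(h(x)+h(x'))},
\]
and put $V_y=V(D_y-y)$. By Lemma~\ref{l:elec}(c), $V_y$ is the mean duration of an excursion from $y^-$ into $D_y$. We have $ce^{2\lambda\ext(D)}\le V(D)\le C|D|e^{2\lambda\ext(D)}$. It is convenient to use the weights $W=pq^{-2}w$.

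\begin{lemma}\label{l:strength}
The animals of $\D$ with extent at least $n$ have weight $e^{-\zeta n+o(n)}$, and $W(D\in\D:V(D)>s)=s^{-\gamma+o(1)}$. There is $\alpha\in(0,1\wedge\gamma)$ with $\sum_{\D_0}WV^{\gamma+\alpha}<\infty$.
\end{lemma}
\begin{proof}
Attaching the edge $[-e_1,0]$ and translating maps $\A_n$ injectively into $\D$, and changes weights by a bounded factor. So the first claim follows from Lemma~\ref{l:cost}. By Proposition~\ref{p:necks}, the animals of $\D_0$ with extent at least $n$ have weight at most $e^{-(\zeta+\beta)n}$. All moments of $|D|$ are finite by \eqref{e:finite}, and the claims on $V$ follow from H\"older's inequality.
\end{proof}

\begin{lemma}\label{l:lower}
We have $\Pb[\tau_1>t]\ge t^{-\gamma-o(1)}$.
\end{lemma}
\begin{proof}
Let $K=K_t$. On $\{\sigma_{2K}<\infty\}$ put $y=X_{\sigma_{2K}}+e_1$. The edges touching $\{h\ge h(y)\}$ are independent of the past. By Lemma~\ref{l:strength} and \eqref{e:finite}, with conditional probability $t^{-\gamma+o(1)}$ the vertex $y$ is an entrance with $V_y>2t$ and $|D_y|\le(\log t)^{d+1}$. The walk then steps to $y$ with probability at least $c$. By Lemma~\ref{l:elec}(c) and the Paley--Zygmund inequality, the excursion lasts longer than $t$ with probability at least $c/|D_y|$. It contains no regeneration time. On $\Reg_t$ it lies in a block of index between $1$ and $CK$. So $CK\,\Pb[\tau_1>t]\ge t^{-\gamma-o(1)}$.
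\end{proof}

\subsection{It is unlikely to see a second trap near a deep one}

From now on $\eps=1/100$, $t$ is large, $K=K_t$ and $m=(\log t)/(2\lambda)$. Thus $e^{2\lambda m}=t$ and $e^{\zeta m}=t^\gamma$. For $\eta\in(0,\eps)$ let
\[
\mathsf{Deep}=\{\BK(z)\ge(1-\eta)m\text{ for some }z\in B(0,K^3)\}.
\]
By \eqref{e:zeta}, this event has probability at most $t^{-\gamma(1-\eta)+o(1)}$.

\begin{proposition}\label{p:env}
There is $\delta_1>0$, independent of $\eta$, with the following property. Outside an event of probability $t^{-\gamma(1-\eta)-\delta_1}$, on $\mathsf{Deep}$ there are a level $a$ and a finite cluster $D$ in $\{h\ge a\}$ such that:
\begin{enumerate}
\item[(E1)] $D\subset B(0,2K^3)$, $\diam D\le Cm$, $\min_Dh<a+1$ and $m/2\le\ext(D)\le(1+\eps)m$;
\item[(E2)] $D$ is joined to infinity in $\{h\ge a-\eps m\}$;
\item[(E3)] every interval of length $\eps m/2$ in the range of heights of $D$ contains a cut-edge of $D$;
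\item[(E4)] for $z\in B(0,K^4)\setminus D$, the cluster of $z$ in $\{h(z)-\eps m\le h\le h(z)\}\setminus D$ is infinite whenever it reaches a height less than $h(z)-\eps m+1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $z_0$ realise $\mathsf{Deep}$, and let $n$ be the integer with $n<\BK(z_0)\le n+1$. By \eqref{e:zeta} we may assume $n\le2m$. Apply Lemma~\ref{l:narrow} to $z_0$ and the half-space $\{h\ge h(z_0)-n\}$. Let $a$ be the level it provides, and $D$ the cluster of $z_0$ in $\{h\ge a\}$. Then (E2) holds, $\min_Dh<a+1$, $\diam D\le Cm$ and $\ext(D)\ge(1-\eta)m-o(m)$.

There are $t^{o(1)}$ choices for $z_0$, $n$, $a$ and a lowest vertex of $D$. By \eqref{e:seal}, a given $D$ occurs with probability at most $t^{o(1)}w(D)$. By Lemma~\ref{l:cost}, these probabilities sum to at most $t^{-\gamma(1-\eta)+o(1)}$. The sum is smaller by a fixed power of $t$ if we require $\ext(D)>(1+\eps)m$. By Proposition~\ref{p:necks} with $\eps/4$, the same is true if some interval of length $\eps m/2$ contains fewer than $\beta m/2$ necks. Discarding these cases gives (E1) and (E3).

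For (E4) we use the slab exploration of \cite{CCN}. Given that $D$ occurs, the edges not touching $D$ are i.i.d. Fix $z$, and go downwards through the necks contained in $[h(z)-\eps m+1,h(z)]$. Before treating a neck, reveal all edges touching the region above it. Suppose that an open path from $z$, avoiding $D$ and staying at height at most $h(z)$, enters the neck. By Lemma~\ref{l:slab}, a chosen entry point is joined to infinity inside the neck and outside $D$ with conditional probability at least $c$. So (E4) fails at $z$ with probability at most $(1-c)^{\beta m/2}$. A union bound over $z$ ends the proof.
\end{proof}

\subsection{Choosing where to collapse the trap}

We need a cut-edge that can be recognised from below. Say that $x$ is \emph{bridged to} $y$ if $[x^-,x]$ and $[y^-,y]$ are open and, after removal of both, the cluster of $x$ is finite, with $x$ as only lowest vertex and $y^-$ as only highest vertex. If in addition $y$ is an entrance, then so is $x$, and $[y^-,y]$ is a cut-edge of $D_x$.

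Call $y$ a \emph{gate} if $y^-\in B(0,K^4)$ and some $x$ with $h(x)\le h(y)-20\eps m$ is bridged to $y$. It is a \emph{first gate} if moreover no gate is bridged to $y$. These properties depend only on the edges touching $U_y$.

\begin{lemma}\label{l:gate}
Assume (E1)--(E4). Exactly one entrance $y$ is a first gate. The edge $[y^-,y]$ is a cut-edge of $D$, and $a+19\eps m\le h(y)\le a+22\eps m$. Moreover $\BK_K\le23\eps m$ on $D\setminus D_y$, and $\BK_K\le3\eps m$ on $(B(0,K^3)\cap\Kinf)\setminus D$.
\end{lemma}
\begin{proof}
Let $y$ be an entrance and a gate, with $x$ as in the definition. Follow a path in $D_x$ from $y^-$ to $x$, avoiding $y$, until its height is less than $h(y^-)-\eps m+1$. The cluster of $y^-$ in $\{h(y^-)-\eps m\le h\le h(y^-)\}$ lies in $D_x$ and is finite. By (E4), the stopped path meets $D$. Every infinite self-avoiding open path from $D_x$ passes through $x^-$, so (E2) gives $h(x^-)\ge a-\eps m$. Hence $h(y)\ge a+19\eps m$. The stopped path therefore lies above $a$, and $y^-,y\in D$.

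By (E3), $D$ has a cut-edge at heights between $h(y^-)-\eps m$ and $h(y^-)-1$. The part of $D$ above it is connected, contains $y^-$ and avoids $[x^-,x]$, so it lies in $D_x$. Thus $[y^-,y]$, a cut-edge of $D_x$, is a cut-edge of $D$.

Conversely, the upper endpoint of a cut-edge of $D$ is an entrance, and is bridged to every higher such endpoint. By (E3), one of them is a gate of height at most $a+22\eps m$. The lowest entrance that is a gate is first, since a gate bridged to it would be a lower one. No other such entrance is first. The bound on $D\setminus D_y$ follows from (E2).

Let $z\in(B(0,K^3)\cap\Kinf)\setminus D$. Follow an infinite self-avoiding open path from $z$ until it leaves $B(z,K)$, enters $D$ or goes below $h(z)-\eps m$. The first case gives the bound directly. In the second, the entry point has height less than $a+1$, and we continue using (E2). In the third, we apply (E4) to the highest vertex visited so far.
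\end{proof}

\subsection{The duration of a block factorises}

Let $\mathcal Y=\{y\in B(0,K):h(y^-)>0\}$. For $y\in\mathcal Y$, the \emph{collapsed walk} $X^y$ starts at $0$ and moves like $X$, except that from $y$ it returns immediately to $y^-$. Stop it at the first time $\varsigma$ at which it leaves $U_y\cup\{y\}$, and let $N_y$ be its number of visits to $y$. Its quenched law depends only on the edges touching $U_y$. When $y$ is an entrance, we realise $X^y$ by erasing the excursions of $X$ inside $D_y$.

Let $\mathsf A_y$ be the event that all of the following hold:
\begin{itemize}
\item $y$ is a first gate, $[-e_1,0]$ is open, and $0$ is joined to infinity in $U_y$;
\item $\varsigma<\infty$, and $X^y_{[0,\varsigma]}$ has positive height at all positive times;
\item this finite path has no regeneration time up to its first visit to $y$.
\end{itemize}
Define
\[
\nu_t(j)=\frac{q}{p\,\PR_0[\mathsf N]}\sum_{y\in\mathcal Y}\PR_0[\mathsf A_y,N_y=j],\qquad1\le j\le\sqrt t.
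\]
The next statement plays the role of the description in \cite{FK} of a block conditioned to meet a large edge.

\begin{proposition}\label{p:factor}
There are $\eta,\delta>0$ such that the following holds for large $t$. If $f:[0,\infty)\to[0,1]$ vanishes on $[0,t^{1-\eta/2}]$ and has Lipschitz constant at most $t^{-(1-\eta/2)}$, then
\[
\Bigl|\Eb[f(\tau_1)]-\sum_j\nu_t(j)\sum_{D\in\D}W(D)f(jV(D))\Bigr|\le t^{-\gamma-\delta}.
\]
\end{proposition}
\begin{proof}
Define
\[
Z_1=\1_{\mathsf N}f(\tau_1),\qquad Z_2=\sum_{y\in\mathcal Y}\1\{\mathsf A_y,\ y\text{ is an entrance},\ N_y\le\sqrt t\}\,f(N_yV_y).
\]
For $D\in\D$, the cluster of $y$ without $[y^-,y]$ equals $y+D$ with probability $w(D)/q$. By \eqref{e:cut}, this event is independent of the edges touching $U_y$. Hence the double sum in the statement equals $\ES_0[Z_2]/\PR_0[\mathsf N]$, and it suffices to bound $\ES_0|Z_1-Z_2|$.

Both variables vanish on $\mathcal I^c$ and are at most $CK^d$. So we may work on $\Reg_t\cap\mathcal I$. By \eqref{e:finite}, we may also assume that every dead-end with entrance in $B(0,K)$ has diameter at most $K$.

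\step{Step 1: environments without a deep trap}
On $\mathsf{Deep}^c$ the bound on visits gives $\tau_1\le K^Ct^{1-\eta}$. If $y\in\mathcal Y$ is a visited entrance and $z$ is a highest vertex of $D_y$, then $\BK(z)\ge\BK(y^-)+\ext(D_y)$. Hence $N_yV_y\le K^Ct^{1-\eta}$ as well, and $Z_1=Z_2=0$.

\step{Step 2: the time spent in the dead-end}
Now fix an environment satisfying (E1)--(E4), and let $y$ be given by Lemma~\ref{l:gate}. Only this $y$ can contribute to $Z_2$. By the same lemma, the walk spends at most $t^{1/4}$ steps outside $D_y$ before $\tau_1$. If $y\notin\mathcal Y$, then on $\mathsf N$ the walk cannot visit $D_y$ before $\tau_1$, and $Z_1=Z_2=0$. So assume $y\in\mathcal Y$.

Let $N$ be the total number of excursions from $y^-$ into $D_y$, and $T$ their total duration. On $\Reg_t$ we have $N\le t^{24\eps}$. Given the walk with these excursions erased, their durations are i.i.d., with mean $V_y$ and variance at most $2|D|V_y^2$. By (E1) and Lemma~\ref{l:gate}, $V_y\le t^{1-18\eps+o(1)}$. Chebyshev's inequality gives
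\begin{equation}\label{e:lln}
P^\omega_0\bigl[N\le t^{24\eps},\ |T-NV_y|>t^{1-3\eps}\bigr]\le t^{-6\eps+o(1)}.
\end{equation}

\step{Step 3: the walk does not come back}
By (E3), $D$ has a cut-edge $[x_0^-,x_0]$ with $h(x_0)\le a+\eps m$. Let $z$ be the position at which $X$ first leaves $U_y\cup D_y$. Then $h(z)\ge h(y^-)$, and $z\notin D$ because $[y^-,y]$ is a cut-edge. On $\Reg_t$ the walk is in $B(0,K^3)$ up to that time, so $\BK_K(z)\le3\eps m$.

A later visit to $\{h\le h(x_0)\}$ would belong to the same block as $z$. It would thus occur before the walk leaves $B(z,K)$. By Lemma~\ref{l:elec}(b), this has quenched probability at most $t^{-15\eps+o(1)}$. We exclude this event and the one in \eqref{e:lln}. Since $D_y$ can only be reached through $x_0$, we then have $N=N_y$.

\step{Step 4: identifying the first block}
If $N_y=0$ then $Z_1=Z_2=0$. Suppose $N_y\ge1$. We claim that $\mathsf A_y$ holds if and only if $\mathsf N$ holds and $y$ is visited before $\tau_1$.

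Between its first visit to $y$ and time $\varsigma$, the collapsed walk passes through $x_0^-$. Consider the part after its last such passage and before $\varsigma$. This part avoids $D_{x_0}$, and its highest vertex $z'$ satisfies $h(y^-)-1\le h(z')<h(y^-)$. Applying (E4) at $z'$ to the reversed path shows that $0$ is joined to infinity in $U_y$.

Next, a regeneration point of the stopped path that precedes the first visit to $y$ must be lower than $x_0^-$. If the stopped path stays at positive heights, then $h(x_0^-)>0$. The erased excursions and the future of the walk all lie above $h(x_0)$. So they affect neither these regeneration times nor the positivity of the height. This proves the claim.

If the two equivalent events fail, then $Z_1=Z_2=0$. If they hold, all excursions into $D_y$ precede $\tau_1$, and $T\le\tau_1\le T+t^{1/4}$. By the Lipschitz bound, $|Z_1-Z_2|\le t^{-2\eps}$.

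Collecting the errors and using Proposition~\ref{p:env},
\[
\ES_0|Z_1-Z_2|\le t^{-\gamma(1-\eta)+o(1)}\bigl(t^{-2\eps}+t^{-\delta_1}\bigr).
\]
Since $\delta_1$ does not depend on $\eta$, we conclude by taking $\eta$ small.
\end{proof}

\section{Tail of the regeneration times}\label{s:renewal}

\subsection{A renewal equation for the strength}

Let $\mathcal B$ be the set of $B\in\D_0$ with a unique highest vertex $b$, and put $H(B)=h(b+e_1)$. For $D\in\D$, let $B\circ D$ consist of $B$, the edge $[b,b+e_1]$ and $b+e_1+D$. By splitting at the lowest cut-edge, every element of $\D\setminus\D_0$ is uniquely of this form. By \eqref{e:cut} and the definitions,
\begin{equation}\label{e:product}
W(B\circ D)=W(B)W(D),\qquad V(B\circ D)=V(B)+e^{2\lambda H(B)}V(D),
\end{equation}
and $\ext(B\circ D)=H(B)+\ext(D)$. Define the measure
\[
\varrho=\sum_{B\in\mathcal B}W(B)e^{\zeta H(B)}\delta_{2\lambda H(B)}.
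\]
Fix $\iota\in(0,1]$, let $f(x)=\min\{1,(x-1)_+/\iota\}$, and put
\[
\psi(u)=e^{\gamma u}\sum_{D\in\D}W(D)f(e^{-u}V(D)),\qquad g(u)=e^{\gamma u}\,\Eb[f(e^{-u}\tau_1)].
\]

\begin{lemma}\label{l:renewal}
The measure $\varrho$ is a probability on $[2\lambda h(e_1),\infty)$ with an exponential moment. It is non-arithmetic if $\vec\ell$ is irrational. Moreover $\psi(u)-\psi*\varrho(u)=O(e^{-cu})$ as $u\to+\infty$.
\end{lemma}
\begin{proof}
Iterating the decomposition gives
\[
\sum_\D We^{s\,\ext}=\sum_{\D_0}We^{s\,\ext}\ \sum_{k\ge0}\Bigl(\sum_{\mathcal B}We^{sH}\Bigr)^k.
\]
By Lemma~\ref{l:strength}, the sums over $\D_0$ and $\mathcal B$ are finite and continuous for $s$ near $\zeta$. The left side is finite for $s<\zeta$ and infinite for $s>\zeta$. So $\sum_{\mathcal B}We^{\zeta H}=1$, and $\varrho$ has an exponential moment.

The single vertex belongs to $\mathcal B$ and has $H=h(e_1)$. The path with steps $e_1,e_i,e_1$ is a concatenation of elements of $\mathcal B$ whose values of $H$ add up to $h(3e_1+e_i)$. Thus the support of $\varrho$ generates the group $2\lambda h(\Z^d)$.

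Write $s=e^u$. By \eqref{e:product} and $\zeta=2\lambda\gamma$, the quantity $s^{-\gamma}(\psi-\psi*\varrho)(u)$ equals
\[
\sum_{\D_0}Wf(V/s)+\sum_{B,D}W(B)W(D)\Bigl[f\Bigl(\frac{V(B)+e^{2\lambda H(B)}V(D)}s\Bigr)-f\Bigl(\frac{e^{2\lambda H(B)}V(D)}s\Bigr)\Bigr].
\]
The first sum and the terms with $V(B)>s/2$ contribute $O(s^{-\gamma-\alpha})$. Any other bracket vanishes unless $e^{2\lambda H(B)}V(D)>s/2$. Since $e^{2\lambda H(B)}\le CV(B)$, it is at most
\[
C\,(V(B)/s)^\alpha\,(V(B)V(D)/s)^{\gamma-\alpha/2}.
\]
By Lemma~\ref{l:strength} these terms sum to $O(s^{-\gamma-\alpha/2})$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:tail}}

\step{Step 1: the function $g$ satisfies the same equation}
Let $t=e^u$ be large. Proposition~\ref{p:factor}, applied to $f(e^{s-u}\,\cdot)$, gives
\begin{equation}\label{e:gpsi}
g(u-s)=\sum_j\nu_t(j)j^\gamma\psi(u-s-\log j)+O(t^{-\delta}),\qquad0\le s\le\eta u/4.
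\end{equation}
By Lemmas~\ref{l:regular} and~\ref{l:strength}, both $g$ and $\psi$ are at most $t^{o(1)}$ on $(-\infty,u]$, and $\psi\ge t^{-o(1)}$ on $[u/2,u]$. Taking $s=0$ in \eqref{e:gpsi} therefore shows that $\sum_j\nu_t(j)j^\gamma\le t^{o(1)}$.

Now integrate against $\varrho(ds)$. The range $s>\eta u/4$ contributes $O(t^{-c})$ to both sides, by the exponential moment. So $r=g-g*\varrho$ satisfies
\[
r(u)=\sum_j\nu_t(j)j^\gamma(\psi-\psi*\varrho)(u-\log j)+O(t^{-c})=O(e^{-c'u}),
\]
where we used Lemma~\ref{l:renewal} and $\log j\le u/2$. Since $g(u)\le e^{\gamma u}$, the function $r$ also decays exponentially at $-\infty$. It is continuous, hence directly Riemann integrable.

\step{Step 2: the limit exists and is positive}
We have $g*\varrho^{*k}\to0$ pointwise, so $g=\sum_{k\ge0}r*\varrho^{*k}$. The key renewal theorem \cite[Section XI.1]{Fe} yields
\[
g(u)\to c_\iota:=\int_\R r(v)\,dv\Big/\int s\,\varrho(ds).
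\]
Suppose that $c_\iota=0$. Then
\[
\int_0^\infty g(u-s)\,\varrho((s,\infty))\,ds=\int_{-\infty}^ur(v)\,dv=O(e^{-c'u}).
\]
As $\varrho((s,\infty))=1$ for $s<2\lambda h(e_1)$, this forces $\Pb[\tau_1>2e^u]=O(e^{-(\gamma+c')u})$. That contradicts Lemma~\ref{l:lower}, so $c_\iota>0$.

\step{Step 3: conclusion}
We have $\Pb[\tau_1>(1+\iota)t]\le\Eb[f(\tau_1/t)]\le\Pb[\tau_1>t]$. Hence all limit points of $t^\gamma\Pb[\tau_1>t]$ lie in $[c_\iota,(1+\iota)^\gamma c_\iota]$. Letting $\iota\to0$ shows that the limit exists, and that it is positive and finite.\qed

\section{Process convergence}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\step{Step 1: the regeneration process}
Take $\theta=1$ if $\gamma=1$, $\theta=1/2$ if $\gamma=2$, and $\theta=0$ otherwise. Under $\PR$, $\bS_n$ is a normalised sum of i.i.d.\ vectors. Its first component converges to a Brownian motion with covariance $\Sigma=\overline{\mathrm{Cov}}(X_{\tau_1})$. If $\gamma>2$, the whole process converges to a Brownian motion, by Lemma~\ref{l:regular} and Donsker's theorem.

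In the other cases, Proposition~\ref{p:tail} and the classical functional limit theorems \cite[Chapter 4]{Wh} give the limit of the second component. It is a multiple of a stable subordinator if $\gamma<1$, and $C_\tau t$ if $\gamma=1$. It is a multiple of a centred stable process without negative jumps if $1<\gamma<2$, and a non-degenerate Brownian motion if $\gamma=2$. The pair is tight, and every limit point is a L\'evy process. For $\gamma<2$ its two components are independent, since one is continuous and the other has no Gaussian part. For $\gamma=2$ they are independent because the covariance of the truncated increments vanishes on the scale $\sqrt n\,a_n$.

So $\bS_n$ converges under $\PR$. By Theorem~\ref{t:transfer}, it has the same limit under $P^\omega_0$ for ${\bf P}$-almost every $\omega$.

\step{Step 2: inversion}
Let $N(s)$ be the number of blocks of index at least $1$ completed by time $s$. By Proposition~\ref{p:regen} and the Borel--Cantelli lemma, $\PR$-a.s.,
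\begin{equation}\label{e:approx}
\max_{k\le s}\Bigl|X_k-\sum_{1\le i\le N(k)}(X_{\tau_{i+1}}-X_{\tau_i})\Bigr|=O(K_s).
\end{equation}
An event of full $\PR$-probability has full $P^\omega_0$-probability for almost every $\omega$. Fix such an $\omega$, and put $v_0=\bar v/|\bar v|$. The rest of the argument takes place under $P^\omega_0$.

If $\gamma<1$, use $\bS_{\lfloor n^\gamma\rfloor}$. The inverse map is continuous at strictly increasing unbounded paths \cite[Section 13.6]{Wh}. So $N(nt)/n^\gamma$ converges to a multiple of $\mathcal S_\gamma^{-1}$, jointly with the first component. Composition is continuous at continuous paths \cite[Section 13.2]{Wh}. Together with \eqref{e:approx} and $\Pi\bar v=0$, this gives part 5. The matrix $\Pi\Sigma\Pi$ has rank $d-1$ by Proposition~\ref{p:regen}(iv). For $\gamma=1$, the same argument with $\bS_{\lfloor n/\log n\rfloor}$ gives part 4.

If $1<\gamma\le2$, then $v=\bar v/\mu$. By \eqref{e:approx}, locally uniformly in $t$,
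\[
X_{\lfloor nt\rfloor}-ntv=\bar v\,\bigl(N(nt)-nt/\mu\bigr)+O_P(\sqrt n),
\]
and $\sqrt n=o(a_n)$. By \cite[Theorem 7.3.2]{Wh}, $M_1$-convergence of the centred clock to $Y$ implies that $(N(nt)-nt/\mu)/a_n\to-\mu^{-1}Y(t/\mu)$ in $M_1$. This gives part 3. It also gives part 2, where the limit is continuous.

If $\gamma>2$, the first $n$ durations are all $o(\sqrt n)$ almost surely. Up to $o(\sqrt n)$, the vector $X_{\lfloor nt\rfloor}-ntv$ then equals
\[
\sum_{1\le i\le N(nt)}\bigl(X_{\tau_{i+1}}-X_{\tau_i}-(\tau_{i+1}-\tau_i)v\bigr).
\]
After division by $\sqrt n$, this is a fixed linear image of $\bS_n$ at time $N(nt)/n$, and $N(nt)/n\to t/\mu$. The limit is a Brownian motion whose law does not depend on $\omega$. It is therefore the annealed limit of Theorem~\ref{t:known}, which proves part 1.
\end{proof}

\appendix
\section{Estimates on electrical networks}

\begin{lemma}\label{l:elec}
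Let $z\in\Kinf$ and $r\ge1$, and stop the walk started at $z$ when it leaves $B(z,r)$.
\begin{enumerate}
\item[(a)] Its number of visits to $z$ is geometric, with mean at most $Cr^de^{2\lambda\BK_r(z)}$.
\item[(b)] It visits $B(z,r)\cap\{h\le s\}$ with probability at most $Cr^{2d}e^{-2\lambda(h(z)-\BK_r(z)-s)}$.
\item[(c)] If $y$ is an entrance, the duration $\xi$ of an excursion from $y^-$ into $D_y$ has mean $V_y$, and $E[\xi^2]\le2|D_y|V_y^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use standard facts from \cite[Chapter 2]{LP}. Let $\pi(u)\le Ce^{2\lambda h(u)}$ be the total conductance at $u$, and let $\mathcal R$ be the effective resistance from $z$ to $B(z,r)^c$. Keeping only a self-avoiding path that realises $\BK_r(z)$ gives
\[
\mathcal R\le Cr^de^{-2\lambda(h(z)-\BK_r(z))}.
\]
By reversibility, the mean number of visits to $u$ is at most $\pi(u)\mathcal R$. Take $u=z$ for (a), and sum over $u$ for (b).

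For (c), $\xi$ is the return time to $y^-$ in the network formed by $D_y$ and $[y^-,y]$. Its mean is twice the total conductance divided by that of $[y^-,y]$, which is $V_y$. This edge has the smallest conductance in the network. By the commute time identity, the mean hitting time of $y^-$ from any vertex is at most $|D_y|V_y$. Write $\xi(\xi+1)/2=\sum_{0\le k<\xi}(\xi-k)$ and apply the Markov property to each term.
\end{proof}

\end{document}
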